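\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{ex}{Example}[section]
\newtheorem{ass}{Assumption}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\polylog}{polylog}
\begin{document}

\title{The Kesten--Stigum Threshold Is the Computational Threshold for Community Detection in Quasirandom Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Spectral methods detect the communities of a stochastic block model (SBM) down to the Kesten--Stigum threshold, and it is conjectured that no efficient method does better. We prove a worst-case form of this conjecture. Consider the graphs on which every Lipschitz criterion for fitting a bounded number of communities scores at least as well as on a given SBM, and the graphs on which every such criterion scores as it does on an Erd\H{o}s--R\'enyi graph. Take any SBM with a fixed number of blocks, equal expected degrees, and degrees at least $\exp(\log^{\beta}n)$ for some $\beta>1/2$. Above the threshold, the two classes can be separated in polynomial time. At or below it they cannot, unless the randomized Exponential Time Hypothesis fails. No average-case assumption is used. We also treat the problem of finding a partition, and networks with Gaussian weights.
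\end{abstract}

\section{Introduction}

Spectral clustering is the usual way to look for communities in a large network, and the stochastic block model (SBM) is the usual model in which to analyze it. Su, Wang and Zhang (2020) prove that K-means, applied to the leading eigenvectors of the graph Laplacian, classifies every node correctly. They need the degrees to be large relative to $\log n$, to the number $K$ of communities, and to the inverse of the signal eigenvalues, and they leave open how far these requirements can be lowered. The logarithmic requirement is now well understood; see Abbe, Fan, Wang and Zhong (2020) and Deng, Ling and Strohmer (2021).

The requirement on the eigenvalues is of a different kind. Let $np$ be the expected degree, with $p$ small, and let $\sigma$ be the second largest eigenvalue in absolute value of the population Laplacian. The communities produce an outlying sample eigenvalue only if $np\sigma^2>1$. This is the Kesten--Stigum (KS) threshold. Decelle, Krzakala, Moore and Zdeborov\'a (2011) conjecture that it is the limit of all efficient algorithms. Efficient algorithms do reach it (Bordenave, Lelarge and Massouli\'e, 2018; Abbe and Sandon, 2018; Dong and McKenzie, 2026), while exhaustive search goes well below it when $K$ is large (Banks, Moore, Neeman and Netrapalli, 2016). The conjecture thus decides whether the eigenvalue conditions in the theory of spectral clustering reflect a weakness of the method or the difficulty of the problem.

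The evidence for the conjecture concerns restricted algorithms, such as low-degree polynomials (Hopkins and Steurer, 2017; Sohn and Wein, 2025) and certain semidefinite programs (Banks, Mohanty and Raghavendra, 2021). Reductions between planted problems (Brennan and Bresler, 2020) apply to all algorithms, but start from average-case conjectures. There are known obstacles to deriving average-case hardness from the worst-case hardness of satisfiability (Bogdanov and Trevisan, 2006).

In this paper we derive the KS threshold, with its exact constant, from the worst-case hardness of 3-SAT. To do so we ask that an algorithm work on every graph that looks like the model, and not only on most samples from it. For each partition of the nodes into at most $k$ parts, we record how many neighbors each node has in each part. A graph is \emph{clustered} if every Lipschitz criterion based on these counts has an optimum at least as good as in the SBM. It is \emph{structureless} if every such criterion has the same optimum as in an Erd\H{o}s--R\'enyi (ER) graph. The definitions mention no eigenvalue. Nevertheless, the two classes can be separated efficiently exactly when the SBM is above the KS threshold.

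Two lines of work are closest to ours. David and Feige (2016), Bafna, Hsieh and Kothari (2025), and Buhai, Hua, Steurer and V\'ari-Kakas (2025) prove worst-case hardness of coloring problems on expanders. Harrow and Montanaro (2013) show that it is hard to find a product vector in a subspace, and Barak et al.\ (2012) deduce that it is hard to find a vector with a large fourth moment. We add to these results in three respects. First, our negative instances do not merely lack a good partition: they match a random graph in all criteria at once. Second, our lower bound meets an algorithm at a sharp threshold. Third, it holds for every block matrix with equal expected degrees, whether assortative, disassortative or mixed. We know of no earlier derivation of the KS threshold from a worst-case assumption.

Several tools are borrowed. The reduction starts from the theorem of Harrow and Montanaro. Contrasting a discrete solution with Gaussian ones is a familiar idea in hardness of approximation (Khot, Kindler, Mossel and O'Donnell, 2007). We pass from graphs to Gaussian matrices in the spirit of Dembo, Montanari and Sen (2017), and we use the second moment bound for a spherical spike of Montanari, Reichman and Zeitouni (2015). Our algorithm is a variant of those of Gu\'edon and Vershynin (2016) and Montanari and Sen (2016). The main contribution is the lower bound. It does not prove the average-case conjecture, and it does not cover bounded or logarithmic degrees.

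Section \ref{sec:main} states the main results, and Section \ref{sec:ext} gives two extensions. Section \ref{sec:strategy} explains the reduction, and Section \ref{sec:concl} concludes. All proofs are in the appendices.

\textit{Notation.} We write $[M]_{i\cdot}$ for the $i$-th row of $M$, $\|\cdot\|$ for the Euclidean or spectral norm, $\|\cdot\|_F$ for the Frobenius norm, and $\iota_n$ for the vector of ones. Let $\|M\|_{\infty\to1}=\max_{x,x'\in\{\pm1\}^n}x^TMx'$, and let $\dist$ be the $1$-Wasserstein distance. The symmetric $n\times n$ matrix $W$ has independent entries $N(0,1/n)$ above the diagonal and $N(0,2/n)$ on it, and is independent of everything else. ``W.p.a.1'' means with probability approaching one. Constants $C$ do not depend on $n$.

\section{The computational threshold}\label{sec:main}

\subsection{Basic setup}

Fix $K\ge2$ and a probability vector $\pi\in(0,1)^K$. The labels $g_1,\ldots,g_n$ are drawn independently from $\pi$. Given the labels, the edges are independent, and nodes $i\neq j$ are joined with probability $B_{g_ig_j}$, where
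\[
B_{ab}=p+\frac{\sqrt d}{n}\Delta_{ab},\qquad d=np(1-p).
\]
The ER graph corresponds to $\Delta=0$.

\begin{ass}\label{ass:model}
$\pi$ and $\Delta$ are rational and do not depend on $n$, $\Delta$ is symmetric, and $\Delta\pi=0$.
\end{ass}

\begin{ass}\label{ass:degree}
$p=p_n$ is rational and computable in time polynomial in $n$. For some $\beta\in(1/2,1)$ and all large $n$, $d\ge\exp(\log^\beta n)$.
\end{ass}

The condition $\Delta\pi=0$ says that all communities have the same expected degree. Assumption \ref{ass:degree} covers dense graphs and all degrees $n^{c}$ with $0<c<1$, and in these cases $\beta$ can be arbitrarily close to $1$. We can write
\[
\Delta_{ab}=\sum_{l=1}^{K-1}\theta_lf_l(a)f_l(b),\qquad \theta:=|\theta_1|\ge\cdots\ge|\theta_{K-1}|,
\]
where $1,f_1,\ldots,f_{K-1}$ are orthonormal in $L^2(\pi)$. The nontrivial eigenvalues of the population Laplacian are asymptotically $\theta_l\sqrt d/(np)$, so the KS threshold is $\theta=1$.

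We represent any graph with adjacency matrix $A$ by the standardized matrix
\[
X=d^{-1/2}\left(A-p(\iota_n\iota_n^T-I_n)\right),
\]
and write $X^{\rm SBM}$ and $X^{\rm ER}$ for the two random models.

\subsection{Clustered and structureless graphs}

Let $Z$ be the $n\times k$ membership matrix of a partition into $k$ possibly empty parts, with rows $z_i^T$. Its \emph{profile} $\nu(Z,X)$ is the empirical distribution of the points
\[
s_i=\left(z_i,\ z_i[XZ]_{i\cdot}\right)\in\R^k\times\R^{k\times k},\qquad i=1,\ldots,n.
\]
The point $s_i$ records the part of node $i$ and its standardized number of neighbors in each part. The mean of the profile is $(Z^T\iota_n/n,\ Z^TXZ/n)$, which lists the sizes of the parts and the standardized edge counts between them. Profiles are a version of the $k$-profiles that Backhausz and Szegedy (2022) use to define graph limits.

A \emph{score of order $k$} is a function $\varphi$ from the integrable distributions on $\R^k\times\R^{k\times k}$ to $[0,1]$ that is $1$-Lipschitz for $\dist$. Its optimum is
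\[
V_\varphi(X)=\max_Z\varphi(\nu(Z,X)).
\]
After scaling and truncation, scores include cut sizes, least squares fits of a block model with part sizes bounded below, and node-wise criteria such as the average margin by which a node prefers its own part. Define the clustered and the structureless graphs on $n$ nodes by
\begin{align*}
\Y_n(k,\varepsilon)&=\{X:\ V_\varphi(X)\ge\E V_\varphi(X^{\rm SBM})-\varepsilon\ \text{ for all scores of order at most }k\},\\
\N_n(k,\varepsilon)&=\{X:\ |V_\varphi(X)-\E V_\varphi(X^{\rm ER})|\le\varepsilon\ \text{ for all scores of order at most }k\}.
\end{align*}
Both classes shrink as $k$ grows and $\varepsilon$ decreases.

\begin{lem}\label{lem:typical}
If Assumptions \ref{ass:model} and \ref{ass:degree} hold, then for all $k$ and $\varepsilon>0$, $X^{\rm SBM}\in\Y_n(k,\varepsilon)$ and $X^{\rm ER}\in\N_n(k,\varepsilon)$ w.p.a.1.
\end{lem}

An algorithm \emph{separates} the classes if, for all large $n$, it accepts each graph in $\Y_n(k,\varepsilon)$ and rejects each graph in $\N_n(k,\varepsilon)$ with probability at least $2/3$. By Lemma \ref{lem:typical}, such an algorithm also solves the usual detection problem.

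\begin{ex}\label{ex:sym}\rm
In the symmetric model, $\pi=\iota_K/K$ and $\Delta=\theta(KI_K-\iota_K\iota_K^T)$. Put
\[
\theta^*_K=2\sqrt{\log K/(K-1)}.
\]
If $\theta>\theta_K^*$, exhaustive search separates $\Y_n(K,\varepsilon)$ from $\N_n(K,\varepsilon)$ for small $\varepsilon$; see Appendix \ref{app:ext}. We have $\theta_K^*<1$ for $K\ge11$, and $\theta^*_K\to0$ as $K\to\infty$.
\end{ex}

\subsection{Above the threshold}

\begin{thm}\label{thm:easy}
Suppose Assumptions \ref{ass:model} and \ref{ass:degree} hold and $\theta>1$. Then for some $k$ and $\varepsilon>0$, a deterministic polynomial-time algorithm separates $\Y_n(k,\varepsilon)$ from $\N_n(k,\varepsilon)$.
\end{thm}

A structureless graph may have large eigenvalues with localized eigenvectors. The algorithm therefore computes a semidefinite relaxation of the top eigenvalue in which the coordinates are bounded. This plays the role of regularization in spectral clustering.

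\subsection{At and below the threshold}

Our main theorem is an unconditional reduction.

\begin{thm}\label{thm:hard}
Suppose Assumptions \ref{ass:model} and \ref{ass:degree} hold and $\theta\le1$. Fix $k$, $\varepsilon>0$ and a rational $\alpha\in(1/(2\beta),1)$. There is a randomized algorithm that maps a 3-CNF formula with $m$ clauses to a graph $X$ on $n=\lceil\exp(m^\alpha)\rceil$ nodes in time polynomial in $n$. As $m\to\infty$, uniformly over formulas, the following hold w.p.a.1.
\begin{enumerate}
\item If the formula is satisfiable, then $X\in\Y_n(k,\varepsilon)$.
\item If the formula is unsatisfiable, then $X\in\N_n(k,\varepsilon)$.
\item In both cases, $\|X\|\le2+\varepsilon$.
\end{enumerate}
\end{thm}

The next assumption follows from the randomized Exponential Time Hypothesis (Impagliazzo, Paturi and Zane, 2001).

\begin{ass}\label{ass:eth}
For no $c<1$ can a randomized algorithm with error at most $1/3$ decide the satisfiability of 3-CNF formulas with $m$ clauses in time $\exp(O(m^c))$.
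\end{ass}

\begin{cor}\label{cor:main}
Suppose Assumptions \ref{ass:model}--\ref{ass:eth} hold. There exist $k$ and $\varepsilon>0$ for which $\Y_n(k,\varepsilon)$ and $\N_n(k,\varepsilon)$ can be separated in polynomial time if and only if $\theta>1$. If $\theta\le1$, then for all $k$, $\varepsilon>0$ and $\beta'<2\beta$, no algorithm separates them in time $\exp(O(\log^{\beta'}n))$, even on inputs with $\|X\|\le2+\varepsilon$.
\end{cor}

We make three comments. First, for weak signals the two classes may intersect, and then no algorithm separates them. The lower bound has content when they are disjoint. By Example \ref{ex:sym}, this includes the whole interval $\theta_K^*<\theta\le1$ in the symmetric model.

Second, the hard instances are not exotic. They have independent edges, their matrix of edge probabilities has rank $d^{o(1)}$, and like the ER graph they have no outlying eigenvalue. An efficient test that beats the KS threshold on the SBM would have to use a feature of the random graph that is seen neither by profiles of bounded order nor by the spectral norm.

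Third, the definition of $\Y_n$ is one-sided, as is usual for gap problems. A clustered graph has all the structure of the SBM and may have more. Our positive instances do have additional latent factors, none stronger than the leading community signal.

\section{Extensions}\label{sec:ext}

\subsection{Finding a partition}

Call a partition into $K$ parts \emph{balanced} if the sizes of the parts differ by at most one. Define its \emph{strength} by
\[
h(Z,X)=\frac{K}{(K-1)n}\sum_{i,j}X_{ij}\left(\mathbf 1\{z_i=z_j\}-\frac1K\right).
\]
In Example \ref{ex:sym} the true partition has strength $\theta+o_P(1)$.

\begin{cor}\label{cor:search}
Suppose Assumptions \ref{ass:degree} and \ref{ass:eth} hold, $K\ge11$, and $0<\varepsilon<(1-\theta_K^*)/2$. Consider graphs with $\|X\|\le2+\varepsilon$ that have a balanced partition of strength at least $1-\varepsilon$. No polynomial-time algorithm finds in each such graph, with probability at least $2/3$, a balanced partition of strength at least $\theta_K^*+\varepsilon$.
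\end{cor}

Thus for large $K$ one cannot find even a small fraction of the signal, although the graph is an almost optimal spectral expander and the signal is at the KS level.

\subsection{Networks with Gaussian weights}

Let $M_0$ be the $n\times n$ matrix with entries $\Delta_{g_ig_j}/n$. The spiked Wigner matrix $W+M_0$ is the Gaussian analogue of the SBM. It includes the standard models of sparse principal components with a centered discrete prior.

\begin{cor}\label{cor:gauss}
Theorems \ref{thm:easy} and \ref{thm:hard} and Corollary \ref{cor:main} hold, for every $\beta\in(1/2,1)$, when the inputs are symmetric rational matrices and $X^{\rm SBM}$, $X^{\rm ER}$ are replaced by $W+M_0$, $W$.
\end{cor}

\section{Proof strategy}\label{sec:strategy}

We outline the proof of Theorem \ref{thm:hard}. The reduction gives each node an independent Gaussian vector $w_i$ and a feature vector $\Phi(w_i)$ of orthonormal polynomials. Up to a truncation, it outputs a graph with $\E[X_{ij}|w]=\Phi(w_i)^T\Theta\Phi(w_j)/n$, where $\Theta$ is diagonal and $\|\Theta\|<1$. For every score, this graph behaves like the same mean matrix plus $W$.

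\textbf{Hiding the communities.} From the formula we build subspaces $\T_j$ of symmetric tensors of order $j$, and $\Phi$ consists of the corresponding Hermite polynomials. If the formula is satisfiable, then $y^{\otimes j}\in\T_j$ for a unit vector $y$ and all $j$. We label each node by a fixed function of the projection of $w_i$ along $y$. The community indicators then lie almost in the span of the features. So the graph contains the SBM signal, although the reduction never learns $y$.

\textbf{Gaussian directions.} If the formula is unsatisfiable, every tensor in $\T_j$ is far from a product across every split of its indices. This is the hypothesis of the fourth moment theorem. Hence \emph{every} bounded collection of linear combinations of the features is almost jointly Gaussian.

\textbf{Invisibility.} The mean matrix has growing rank, but a given partition interacts with only boundedly many of its directions. By concentration, we may fix these directions before seeing the noise. What remains is a bounded number of Gaussian spikes. A Gaussian spike of size $\vartheta$ has a likelihood ratio with bounded second moment when $|\vartheta|<1$, and so it changes no optimum. This is where the threshold enters. Below it, Gaussian latent structure is statistically invisible, and discrete structure is computationally indistinguishable from Gaussian structure.

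\section{Conclusion}\label{sec:concl}

For algorithms that must work on all graphs resembling a block model, the KS threshold is the exact computational threshold under the randomized Exponential Time Hypothesis. Two questions remain besides the average-case conjecture. One is whether the result holds at bounded or logarithmic degree, where the negative entries of our mean matrix cannot be realized by edge probabilities. The other is whether the positive instances can be made to match the SBM in every score, instead of dominating it.

\appendix

\section{Proofs of the results in Section \ref{sec:main}}\label{app:main}

Call a sequence of symmetric matrices $M$ \emph{admissible} if $\|M\|\le C$ and $n\max_{ij}|M_{ij}|=o(\sqrt d)$. Let $X(M)$ be the graph with independent edges of probabilities $p+\sqrt d\,M_{ij}$. These lie in $[0,1]$ for large $n$. Put $v_\varphi(M)=\E V_\varphi(W+M)$, where the expectation is over $W$ only. Matching the points $s_i$ of two profiles gives
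\begin{equation}\label{eq:lip}
\begin{split}
\dist(\nu(Z,X),\nu(Z,X'))&\le\frac1n\sum_i\|[(X-X')Z]_{i\cdot}\|\\
&\le\min\Big\{\|X-X'\|,\ \frac1n\sum_{i,j}|X_{ij}-X'_{ij}|\Big\}.
\end{split}
\end{equation}
The last bound also applies to $|V_\varphi(X)-V_\varphi(X')|$.

\begin{proof}[\textbf{Proof of Lemma \ref{lem:typical}}]
Given the labels, $X^{\rm SBM}=X(M_0)$, and $M_0$ is admissible. Also $X^{\rm ER}=X(0)$. By \eqref{eq:lip}, changing one label changes $v_\varphi(M_0)$ by $O(1/n)$, so its variance is $O(1/n)$. Lemma \ref{lem:univ} therefore gives, for each score,
\begin{equation}\label{eq:ref}
V_\varphi(X^{\rm SBM})=\E v_\varphi(M_0)+o_P(1),\qquad V_\varphi(X^{\rm ER})=v_\varphi(0)+o_P(1).
\end{equation}
Scores are bounded, so the expectations satisfy the same relations. Lemmas \ref{lem:norm} and \ref{lem:net} make the conclusion uniform over scores.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:easy}}]
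We take $\theta_1>0$; otherwise replace $X$ by $-X$. The function $\theta-\kappa+(\kappa-\sqrt{\kappa^2-4})/2$ equals $\theta-1>0$ at $\kappa=2$. Fix rationals $\kappa>2$ and $c>0$ such that it exceeds $5c$. Let $q_X(x)=x^T(X-\kappa I)x/n$. For a finite set $\mathcal G\subset\R$, $\max_{x\in\mathcal G^n}q_X(x)$ is the maximum over partitions into $|\mathcal G|$ parts of a linear function of the mean of the profile. The same is true of $\|X\|_{\infty\to1}/n$, with four parts. So Lemma \ref{lem:transfer} applies to both.

\textbf{Step 1: A bounded witness in the SBM.} Let $\mathbf f_l=(f_l(g_i))_{i\le n}$, so that $M_0=\sum_l\theta_l\mathbf f_l\mathbf f_l^T/n$. Let $u=\mathbf f_1/\|\mathbf f_1\|$, and let $P$ project onto the orthogonal complement of the $\mathbf f_l$. Given the labels, $W'=PWP$ and $\xi=PWu\sim N(0,P/n)$ are independent. Put $v=(\kappa I-W')^{-1}\xi$ and $x=\sqrt n(u+v)$. We have $u^TM_0u\to\theta$, $u^TWu\to0$ and $\|W'\|\to2$ in probability. By the semicircle law,
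\begin{align*}
q_{W+M_0}(x)&=\theta-\kappa+\xi^T(\kappa I-W')^{-1}\xi+o_P(1)\\
&=\theta-\kappa+\tfrac12\left(\kappa-\sqrt{\kappa^2-4}\right)+o_P(1).
\end{align*}
W.p.a.1, $\|v\|\le C$. By rotation invariance, the direction of $v$ is uniform in the range of $P$. Hence we can write $\sqrt n\,v=\rho P\gamma$ with $\gamma\sim N(0,I_n)$, $\rho\le C$ w.p.a.1, and $\|\gamma-P\gamma\|=O_P(1)$. The entries of $\sqrt n\,u$ are bounded w.p.a.1. So rounding $x$ to a sufficiently wide and fine finite grid changes it by an arbitrarily small multiple of $\sqrt n$ in norm. Since $\|W+M_0\|\le C$ w.p.a.1, there is a finite $\mathcal G_1$ with $\max_{\mathcal G_1^n}q_{W+M_0}\ge4c$ w.p.a.1.

\textbf{Step 2: The algorithm.} Take an integer $L$ with $\mathcal G_1\subset[-L,L]$, and let
\[
{\rm SDP}(X)=\max\left\{\tr((X-\kappa I)Y)/n:\ Y\succeq0,\ Y_{ii}\le L^2\text{ for all }i\right\}.
\]
Choose $\zeta>0$ with $2(4+\kappa)\zeta(2L+\zeta)\le c$. Choose a finite $\mathcal G_2$ such that rounding to $\mathcal G_2$ changes any centered Gaussian variable of variance at most $L^2$ by at most $\zeta$ in $L^2$. Let $k=\max(4,|\mathcal G_1|,|\mathcal G_2|)$.

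W.p.a.1, $\|W\|_{\infty\to1}\le3n$ and $q_W\le0$ everywhere. By Lemma \ref{lem:transfer}, for small $\varepsilon$ and large $n$, every $X\in\Y_n(k,\varepsilon)$ has ${\rm SDP}(X)\ge\max_{\mathcal G_1^n}q_X\ge3c$, and every $X\in\N_n(k,\varepsilon)$ has
\[
\|X\|_{\infty\to1}\le4n\quad\text{and}\quad\max\nolimits_{\mathcal G_2^n}q_X\le c .
\]
In the latter case, let $Y$ be feasible, let $\gamma\sim N(0,Y)$, and let $x$ be $\gamma$ rounded to $\mathcal G_2$. Grothendieck's inequality, whose constant is less than $2$, gives
\begin{align*}
\frac1n\tr((X-\kappa I)Y)-\E q_X(x)&=\frac1n\sum_{i,j}[X-\kappa I]_{ij}\,\E\left[(\gamma_i-x_i)\gamma_j+x_i(\gamma_j-x_j)\right]\\
&\le2(4+\kappa)\zeta(2L+\zeta)\le c.
\end{align*}
Thus ${\rm SDP}(X)\le2c$. The algorithm computes ${\rm SDP}(X)$ to within $c/4$ and compares it with $5c/2$.
\end{proof}

The proof of Theorem \ref{thm:hard} uses two published results. In the first, $\Xi$ is the acceptance operator of a two-prover protocol with perfect completeness and soundness $2^{-\ell}$, where we take $\ell=\lceil\log_2m\rceil$.

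\begin{lem}[Harrow and Montanaro, 2013, Section 4]\label{lem:hm}
From a 3-CNF formula with $m$ clauses one can construct, in time $\exp(\sqrt m\polylog m)$, a Hermitian matrix $0\preceq\Xi\preceq I$ on $\mathbb C^D\otimes\mathbb C^D$, with $D\le\exp(\sqrt m\polylog m)$, such that the following holds. The maximum of $\psi^*\Xi\psi$ over unit product vectors $\psi=\psi_1\otimes\psi_2$ equals $1$ if the formula is satisfiable, and is at most $\delta=1/m$ otherwise.
\end{lem}

For a symmetric tensor $T\in\Sym^j(\R^N)$, let $J_j(T)$ be its multiple Wiener--It\^o integral divided by $\sqrt{j!}$. This is a polynomial of degree $j$ in a standard Gaussian vector of $\R^N$. The map $J_j$ is an isometry into $L^2$, different orders are orthogonal, and every centered $L^2$ function has an expansion $\sum_{j\ge1}J_j(T_j)$. Let $T^{[s]}$ denote $T$ arranged as an $N^s\times N^{j-s}$ matrix. The next lemma is the fourth moment theorem of Nualart--Peccati and Peccati--Tudor, in its contraction form.

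\begin{lem}[Nourdin and Peccati, 2012, Theorems 5.2.7 and 6.2.3]\label{lem:np}
Consider a sequence of random vectors of fixed length, whose coordinates have the form $J_j(T)$ with fixed orders $j\geq1$, and whose covariance matrices converge. Suppose $\|T^{[s]}(T^{[s]})^T\|_F\to0$ for each coordinate and each $1\le s<j$. Then the vectors converge in law to the centered Gaussian vector with the limiting covariance.
\end{lem}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:hard}}]
We argue along an arbitrary sequence of formulas with $m\to\infty$, which gives uniformity. Fix a rational $\eta\in(0,1)$ with $2K\sqrt\eta\le\varepsilon/2$.

\textbf{Step 1: Subspaces of tensors.} We first pass to real vectors. Identify $\R^N$, $N=D^4$, with the Hermitian matrices on $\mathbb C^D\otimes\mathbb C^D$ under the trace inner product. Then $\R^N\otimes\R^N$ is the space of Hermitian matrices on $(\mathbb C^D)^{\otimes4}$. Let $\tilde\Xi$ act as $\Xi$ on the first and fourth factors, and put $H(T)=(\tilde\Xi T+T\tilde\Xi)/2$. The operator $H$ is symmetric and $\langle T,HT\rangle=\tr(\tilde\Xi T^2)$, so $0\preceq H\preceq I$.

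If the formula is satisfiable, take an optimal $\psi$ and $y=\psi\psi^*$. Then $\|y\|=1$ and $H(y\otimes y)=y\otimes y$. If it is unsatisfiable, then for all unit $x,x'\in\R^N$,
\begin{equation}\label{eq:sound}
\langle x\otimes x',H(x\otimes x')\rangle=\tr\left(\Xi(\rho\otimes\rho')\right)\le\delta.
\end{equation}
Here $\rho$ and $\rho'$ are partial traces of the matrices $x^2$ and $x'^2$. They are positive semidefinite with trace one, so $\rho\otimes\rho'$ is a mixture of projections onto product vectors.

Let $\T_1=\R^N$. For $j\ge2$, compress $H\otimes I$ to $\Sym^j(\R^N)$, and let $\T_j$ be the span of its eigenvectors with eigenvalue at least $1-\delta'$. Any $\delta'\in[\delta/2,\delta]$ will do. In the satisfiable case, $y^{\otimes j}\in\T_j$ for all $j$. In the unsatisfiable case, we claim that
\begin{equation}\label{eq:flat}
\|T^{[s]}\|\le2\sqrt\delta\,\|T\|_F\qquad\text{for all }T\in\T_j\text{ and }1\le s<j.
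\end{equation}
Let $T\in\T_j$, $x\in(\R^N)^{\otimes s}$ and $x'\in(\R^N)^{\otimes(j-s)}$ have unit norm, and let $H'$ act as $H$ on positions $1$ and $s+1$. Since $T$ is symmetric, $\|T-H'T\|^2\le\langle T,(I-H')T\rangle\le\delta$. Taking partial traces of $xx^T$ and $x'x'^T$ and diagonalizing them shows that $\langle x\otimes x',H'(x\otimes x')\rangle$ is an average of terms of the form \eqref{eq:sound}. So $\|H'(x\otimes x')\|^2\le\delta$. The two bounds give $|\langle T,x\otimes x'\rangle|\le2\sqrt\delta$, which is \eqref{eq:flat}.

\textbf{Step 2: Features.} Choose $Q$ such that all $Q\pi_a$ are integers, and split $\{1,\ldots,Q\}$ into $K$ groups of these sizes. For $z\sim N(0,I_Q)$, let $\chi(z)$ be the group containing the index of the largest coordinate. It has law $\pi$. Expand
\[
F_l(z):=f_l(\chi(z))=\sum_{j\ge1}J_j(C_{lj})(z),\qquad C_{lj}\in\Sym^j(\R^Q).
\]
Let $z'$ be a $\rho$-correlated copy of $z$. The joint law of the maximizing indices of $z$ and $z'$ is invariant under simultaneous permutations, so it is a linear combination of the diagonal law and the product law. Therefore
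\[
\sum_j\rho^j\langle C_{lj},C_{l'j}\rangle=\E F_l(z)F_{l'}(z')=c(\rho)\mathbf 1\{l=l'\}
\]
for a function $c$ that does not depend on $l,l'$. Comparing coefficients gives $\langle C_{lj},C_{l'j}\rangle=\mu_j\mathbf 1\{l=l'\}$, with $\mu_j\ge0$ and $\sum_j\mu_j=1$. Fix $t$ such that $\mu:=\sum_{j\le t}\mu_j\ge1-\eta$.

Let $w$ be a $Q\times N$ standard Gaussian matrix, viewed as a vector in $\R^Q\otimes\R^N$. Let $\Phi(w)\in\R^r$ list the polynomials
\[
J_j\left(\mu_j^{-1/2}C_{lj}\otimes T\right)(w),
\]
where $l\le K-1$, $j\le t$, $\mu_j>0$, and $T$ runs over an orthonormal basis of $\T_j$. They are centered and orthonormal. The index $l$ divides them into $K-1$ blocks of a common size $r_0$. Let $\Theta$ be the diagonal matrix that equals $\theta_l'=(1-\eta)\theta_l$ on block $l$. Since $d\ge\exp(m^{\alpha\beta})$ and $\alpha\beta>1/2$, we have $r\le KtN^t=d^{o(1)}$.

\textbf{Step 3: The graph.} Put $b=d^{1/10}$. Draw independent copies $w_1,\ldots,w_n$ of $w$, and let
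\[
u_i=\Phi(w_i)\min\{1,b/\|\Phi(w_i)\|\},\qquad U=(u_1,\ldots,u_n)^T,\qquad M=U\Theta U^T/n.
\]
The reduction outputs $X=X(M)$.

This takes time polynomial in $n$. Indeed, the tensors have $n^{o(1)}$ entries, and the $C_{lj}$ are Gaussian integrals over cones in a fixed dimension. We can choose $\delta'$ at an inverse polynomial distance from all the relevant eigenvalues, so that the $\T_j$ can be computed stably. Thus each edge probability can be computed to within $n^{-3}$. This changes the law of the output by $o(1)$ in total variation, and we ignore it below.

Since $\E\|\Phi\|^2=r$, we have
\begin{equation}\label{eq:clip}
\E\|u_i-\Phi(w_i)\|\le r/b\to0,\qquad \E u_iu_i^T\preceq I_r.
\end{equation}
Also $\E\|U^TU/n-\E u_1u_1^T\|_F^2\le b^4/n\to0$. Hence $\|U\|^2/n\le1+o_P(1)$, and $\|M\|\le1$ w.p.a.1. Moreover $n\max|M_{ij}|\le b^2=o(\sqrt d)$, and $M$ has rank at most $r=o(n)$. So Lemma \ref{lem:norm} proves part 3.

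Fix a score $\varphi$ of order $k'\le k$. By \eqref{eq:lip}, changing one $w_i$ changes $v_\varphi(M)$ by at most $4b^2/n$, so its variance is $O(b^4/n)$. With Lemma \ref{lem:univ}, this gives $V_\varphi(X)=\E v_\varphi(M)+o_P(1)$. In view of \eqref{eq:ref} and Lemma \ref{lem:net}, it remains to prove
\begin{align}
\E v_\varphi(M)&\ge\E v_\varphi(M_0)-\varepsilon/2-o(1)&&\text{in the satisfiable case},\label{eq:yes}\\
\E v_\varphi(M)&=v_\varphi(0)+o(1)&&\text{in the unsatisfiable case}.\label{eq:no}
\end{align}

\textbf{Step 4: Lower bounds.} Suppose the formula is satisfiable. The labels $g_i=\chi(w_iy)$ are independent with law $\pi$, and we use them to form $\mathbf f_l$ and $M_0$. Since $J_j(C_{lj})(wy)=J_j(C_{lj}\otimes y^{\otimes j})(w)$ and $y^{\otimes j}\in\T_j$, the vector $e_l=\E[\Phi(w)F_l(wy)]$ is supported on block $l$ and has $\|e_l\|^2=\mu$. The variable $e_l^T\Phi(w)$ is the projection of $F_l(wy)$ onto the span of the features, so the residual has variance $1-\mu\le\eta$. By \eqref{eq:clip} and the law of large numbers,
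\begin{equation}\label{eq:proj}
\|Ue_l-\mathbf f_l\|_1/n\le\sqrt\eta+o_P(1).
\end{equation}
Expanding in the basis $1,f_1,\ldots,f_{K-1}$ also gives $\E[\Phi(w_i)|g_i]=\sum_lf_l(g_i)e_l$.

Let $Z$ be an optimal partition for $W+M_0$, chosen as a function of $W$ and the labels. Given these, the $u_i$ are independent. Write
\[
U^TZ/n=\sum_le_l\,\mathbf f_l^TZ/n+R,\qquad R=\frac1n\sum_i\left(u_i-\E[\Phi(w_i)|g_i]\right)z_i^T.
\]
The conditional mean of $R$ has Frobenius norm at most $r/(b\min_a\pi_a)$, and its total conditional variance is at most $b^2/n$. So $\|R\|_F=o_P(1)$. Since $\Theta e_l=\theta_l'e_l$,
\[
(M-M_0)Z=\sum_l(\theta_l'Ue_l-\theta_l\mathbf f_l)\,\mathbf f_l^TZ/n+U\Theta R.
\]
We have $\|Z^T\mathbf f_l\|/n\le\|\mathbf f_l\|_1/n\le1+o_P(1)$ and $\|U\Theta R\|_F/\sqrt n=o_P(1)$. By \eqref{eq:proj}, the rows of $(M-M_0)Z$ have average norm at most $(K-1)(\sqrt\eta+\eta)+o_P(1)$. Now \eqref{eq:lip} gives $V_\varphi(W+M)\ge V_\varphi(W+M_0)-\varepsilon/2-o_P(1)$, and \eqref{eq:yes} follows.

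For any formula, the same argument applies without labels. If $Z$ is optimal for $W$, then $\|U^TZ/n\|_F=o_P(1)$, and so $\|MZ\|_F/\sqrt n=o_P(1)$. Hence $\E v_\varphi(M)\ge v_\varphi(0)-o(1)$. This is one half of \eqref{eq:no}.

\textbf{Step 5: Gaussian directions.} From now on the formula is unsatisfiable. Let $k_0=\min(k,r_0)$ and $\bar k=(K-1)k_0$. A \emph{frame} $e=(e_{la})$ consists of $k_0$ orthonormal vectors $e_{l1},\ldots,e_{lk_0}\in\R^r$ supported on block $l$, for each $l$. We claim that
\begin{equation}\label{eq:clt}
\sup_e\ \dist\left(\text{law of }(e_{la}^T\Phi(w))_{l,a},\ N(0,I_{\bar k})\right)\to0.
\end{equation}
Each $e_{la}^T\Phi$ is a sum over $j\le t$ of terms $J_j(S)$, where $S=\mu_j^{-1/2}C_{lj}\otimes T$, $T\in\T_j$ and $\|T\|_F\le1$. The matrix $S^{[s]}$ is the Kronecker product of $\mu_j^{-1/2}C_{lj}^{[s]}$ and $T^{[s]}$. By \eqref{eq:flat},
\[
\|S^{[s]}(S^{[s]})^T\|_F\le\|S^{[s]}\|\,\|S\|_F\le2\sqrt\delta\to0.
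\]
Take any sequence of frames. Pass to a subsequence along which $k_0$ is constant and the covariance matrix of these boundedly many terms converges. By Lemma \ref{lem:np} they converge jointly to a Gaussian vector. So $(e_{la}^T\Phi)_{l,a}$, which has identity covariance, converges in law to $N(0,I_{\bar k})$. Its second moments are bounded, so it also converges in $\dist$. This proves \eqref{eq:clt}.

\textbf{Step 6: Upper bound.} For a frame $e$, put
\[
M_e=\frac1n\sum_{l,a}\theta_l'(Ue_{la})(Ue_{la})^T,\qquad Y_e=V_\varphi(W+M_e).
\]
For each $Z$, there is a frame whose span contains the $k'$ columns of $U^TZ$: in each block, span the corresponding parts of these columns. For that frame $MZ=M_eZ$, so the two matrices give $Z$ the same profile. Therefore $V_\varphi(W+M)\le\sup_eY_e$.

As $\|U\|^2\le nb^2$, we have $|Y_e-Y_{e'}|\le Cb^2\|e-e'\|_F$. The frames have a $1/n$-net of cardinality at most $\exp(Cr\log n)$. For fixed $e$, $Y_e$ is $\sqrt{2/n}$-Lipschitz in the standard Gaussian variables that define $W$, and changing one $w_i$ changes it by at most $Cb^2/n$. By Gaussian concentration and the bounded differences inequality, $Y_e-\E Y_e$ is sub-Gaussian with parameter $Cb^2/\sqrt n$. Consequently
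\begin{equation}\label{eq:sup}
\E v_\varphi(M)\le\sup_e\E Y_e+Cb^2\sqrt{r\log n/n}+Cb^2/n=\sup_e\E Y_e+o(1).
\end{equation}

Fix $e$. By \eqref{eq:clip} and \eqref{eq:clt}, we can couple the independent rows $(e_{la}^Tu_i)_{l,a}$ with independent $N(0,I_{\bar k})$ rows so that the expected distance in each row is at most some $\omega\to0$, uniformly in $e$. Let $x=Ue_{la}$, and let $\gamma\sim N(0,I_n)$ be the corresponding Gaussian column. For every $Z$,
\[
\frac1n\sum_i\left\|\left[(xx^T-\gamma\gamma^T)Z/n\right]_{i\cdot}\right\|\le\frac{\|x-\gamma\|_1}{n}\cdot\frac{\|x\|_1+\|\gamma\|_1}{n}.
\]
The entries of $x$ and $\gamma$ have second moments at most one. By Cauchy--Schwarz, the right side has expectation at most $2(\omega^2+4/n)^{1/2}$. Replacing $\gamma\gamma^T/n$ by $\gamma\gamma^T/\|\gamma\|^2$ costs a further $\E|\|\gamma\|^2/n-1|\le\sqrt{2/n}$ in spectral norm. So by \eqref{eq:lip},
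\[
\E Y_e=\E v_\varphi\Big(\sum_{l,a}\theta_l'x_{la}x_{la}^T\Big)+o(1),
\]
where the $x_{la}$ are independent uniform unit vectors in $\R^n$. Since $|\theta_l'|\le1-\eta$, Lemma \ref{lem:spike} removes these $\bar k$ spikes one at a time. Hence $\E Y_e=v_\varphi(0)+o(1)$ uniformly in $e$. With \eqref{eq:sup}, this completes the proof of \eqref{eq:no}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:main}}]
The case $\theta>1$ is Theorem \ref{thm:easy}. Let $\theta\le1$, and assume without loss of generality that $\beta'\ge1$. Choose $\alpha\in(1/(2\beta),1/\beta')$. Running a separating algorithm on the output of Theorem \ref{thm:hard} decides satisfiability in time $\exp(O(m^{\alpha\beta'}))$, with error at most $1/3+o(1)$. Repetition reduces the error below $1/3$, which contradicts Assumption \ref{ass:eth}.
\end{proof}

\section{Proofs of the results in Section \ref{sec:ext}}\label{app:ext}

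We begin with the first moment bound behind Example \ref{ex:sym}; compare Banks et al.\ (2016). Let $x_Z=\|Z^T\iota_n/n-\iota_K/K\|$ and $N_Z=(ZZ^T-\iota_n\iota_n^T/K)/n$. Then $h(Z,X)=\frac K{K-1}\tr(XN_Z)$ and
\[
\|N_Z\|_F^2=\frac{K-1}{K^2}+\Big(1-\frac2K\Big)x_Z^2\le\Big(\frac{\sqrt{K-1}}K+x_Z\Big)^2.
\]
The variable $\tr(WN_Z)$ is Gaussian with variance $2\|N_Z\|_F^2/n$. A union bound over the $K^n$ partitions gives $\tr(WN_Z)\le(2\sqrt{\log K}+o_P(1))\|N_Z\|_F$ for all $Z$ simultaneously. For $L\ge4\sqrt{\log K}$, put $\psi^*(X)=\max_Z\{h(Z,X)-Lx_Z\}$. It follows that
\begin{equation}\label{eq:first}
\psi^*(W)\le\theta_K^*+o_P(1),\qquad\psi^*(W+M_0)\ge\theta-o_P(1),
\end{equation}
where the second bound uses the true partition. By Lemma \ref{lem:transfer}, computing $\psi^*$ separates the two classes when $\theta>\theta^*_K$ and $\varepsilon$ is small.

\begin{proof}[\textbf{Proof of Corollary \ref{cor:search}}]
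Apply Theorem \ref{thm:hard} to the symmetric model with $\theta=1$, with $k=K$ and a sufficiently small tolerance. W.p.a.1, $\|X\|\le2+\varepsilon$. By \eqref{eq:first} and Lemma \ref{lem:transfer}, w.p.a.1 we have $\psi^*(X)\le\theta_K^*+\varepsilon/2$ in the unsatisfiable case, and $\psi^*(X)\ge1-\varepsilon/2$ in the satisfiable case.

In the first case, no balanced partition has strength $\theta^*_K+\varepsilon$ or more. In the second, $|h|\le C$, so the maximizer has $x_Z\le C/L$. Moving $O(n/L)$ nodes balances it and changes its strength by $O(L^{-1/2})$, because $\|X\|$ is bounded. For $L$ large, the graph therefore has a balanced partition of strength at least $1-\varepsilon$. Running the supposed algorithm and evaluating its output would then decide satisfiability in time $\exp(O(m^\alpha))$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:gauss}}]
Take $p=1/2$. By \eqref{eq:ref} and Lemma \ref{lem:net}, the reference values that define the classes change by $o(1)$. The proof of Theorem \ref{thm:easy} applies to any symmetric matrix. In Theorem \ref{thm:hard}, output $W+M$, rounded to accuracy $n^{-2}$. Gaussian concentration replaces Lemma \ref{lem:univ}, and the bound on $\|W+M\|$ is in the proof of Lemma \ref{lem:norm}.
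\end{proof}

\section{Some technical lemmas}\label{app:lem}

Assumption \ref{ass:degree} is in force throughout. If $M$ is admissible, the entries of $X(M)$ above the diagonal are independent, and uniformly in $i<j$,
\begin{equation}\label{eq:mom}
\E X_{ij}=M_{ij},\qquad{\rm Var}(X_{ij})=(1+o(1))/n,\qquad|X_{ij}-M_{ij}|\le d^{-1/2}.
\end{equation}

\begin{lem}\label{lem:norm}
If $M$ is admissible, then $\|X(M)\|\le2+\|M\|+o_P(1)$. If in addition $\|M\|\le1$ and $M$ has rank $o(n)$, then $\|X(M)\|\le2+o_P(1)$.
\end{lem}

\begin{proof}
Let $G$ be the Gaussian matrix with the same mean and covariance as $X=X(M)$. Corollary 2.7 of Brailovskaya and van Handel (2024) states that, with probability at least $1-ne^{-s}$,
\[
\big|\|X\|-\E\|G\|\big|\le C\left(\sigma_*s^{1/2}+R^{1/3}\sigma^{2/3}s^{2/3}+Rs\right).
\]
Here $R$ bounds the norms of the independent centered summands of $X$, $\sigma^2=\|\E(X-\E X)^2\|$, and $\sigma_*^2=\sup_{\|x\|=\|x'\|=1}{\rm Var}(x^TXx')$. By \eqref{eq:mom}, $R\le d^{-1/2}$, $\sigma\le C$ and $\sigma_*\le Cn^{-1/2}$. With $s=2\log n$ the bound is $o(1)$. Adding independent Gaussian noise to equalize the variances and using Jensen's inequality, we get $\E\|G\|\le\E\|W+M\|+o(1)$. The first claim follows.

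For the second, let $P$ project onto the range of $M$ and let $\gamma\sim N(0,I_n)$. On the unit sphere, the increments of $x^TWx$ have variance at most that of the increments of $2\gamma^Tx/\sqrt n$. By the Sudakov--Fernique inequality, with $a=\|Px\|$,
\begin{align*}
\E\lambda_{\max}(W+M)&\le\E\max_{\|x\|=1}\left\{x^TMx+2\gamma^Tx/\sqrt n\right\}\\
&\le\max_{0\le a\le1}\left\{a^2+2\sqrt{1-a^2}\right\}+2\E\|P\gamma\|/\sqrt n+o(1)=2+o(1).
\end{align*}
The same bound holds for $-(W+M)$. Gaussian concentration then gives $\E\|W+M\|\le2+o(1)$.
\end{proof}

Let $\mathcal P_R$ be the set of distributions on $\R^k\times\R^{k\times k}$ with second moment at most $1+R^2$. It is compact for $\dist$, and it contains all profiles of $X$ when $\|X\|\le R$.

\begin{lem}\label{lem:univ}
If $M$ is admissible, then $V_\varphi(X(M))=v_\varphi(M)+o_P(1)$ for every score $\varphi$.
\end{lem}

\begin{proof}
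By \eqref{eq:lip}, \eqref{eq:mom} and the Efron--Stein inequality, $V_\varphi(X(M))$ has variance $O(1/n)$. It suffices to compare expectations. By \eqref{eq:lip}, we may delete the diagonal of $W+M$.

Both matrices have norm at most some $R$ w.p.a.1. By the Stone--Weierstrass theorem, $\varphi$ is a uniform limit on $\mathcal P_R$ of functions $\tilde\varphi(\nu)=\Psi(\int h_1d\nu,\ldots,\int h_Jd\nu)$, where $\Psi$ is a polynomial and the $h_j$ are smooth with compact support. Such functions are bounded, so we may replace $\varphi$ by $\tilde\varphi$. For $\Lambda>0$, let
\[
F(X)=\frac1{\Lambda n}\log\sum_Z\exp\left(\Lambda n\,\tilde\varphi(\nu(Z,X))\right).
\]
Then $0\le F-V_{\tilde\varphi}\le\Lambda^{-1}\log k$. The entry $X_{ij}=X_{ji}$ enters the profile only through $s_i$ and $s_j$, affinely and with slopes of norm one. So the first three derivatives of $n\tilde\varphi(\nu(Z,X))$ in this entry are bounded uniformly in $Z$ and $X$. Those of $F$ are therefore $O(1/n)$ for fixed $\Lambda$.

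Now replace the entries $X_{ij}$ by $W_{ij}+M_{ij}$ one at a time. By \eqref{eq:mom}, the means agree, the variances differ by $o(1/n)$, and the third absolute central moments are $O(1/(n\sqrt d))$. By Taylor's formula, each replacement changes $\E F$ by $o(n^{-2})$. Sum over $i<j$, let $n\to\infty$, and then let $\Lambda\to\infty$.
\end{proof}

\begin{lem}\label{lem:net}
Let $X,X'$ be random matrices with norms at most $R$ w.p.a.1, and let $a\ge0$. Suppose that $V_\varphi(X)\ge\E V_\varphi(X')-a-o_P(1)$ for each fixed score of order at most $k$. Then this holds uniformly over these scores. The same is true for upper bounds, and with $V_\varphi(X)$ replaced by its expectation.
\end{lem}

\begin{proof}
By the Arzel\`a--Ascoli theorem, for each $\zeta>0$ finitely many scores approximate every score to within $\zeta$ on $\mathcal P_R$. Scores take values in $[0,1]$, so this approximation changes each side by at most $\zeta+o_P(1)$, uniformly over scores.
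\end{proof}

\begin{lem}\label{lem:spike}
Let $x$ be uniform on the unit sphere of $\R^n$ and let $|\vartheta|<1$. For every symmetric $M$ and every score $\varphi$,
\[
\left|\E v_\varphi(M+\vartheta xx^T)-v_\varphi(M)\right|\le(1-\vartheta^2)^{-1/4}\sqrt{2/n}.
\]
\end{lem}

\begin{proof}
The density of $W+\vartheta xx^T$ relative to $W$ is $L(W)=\E_x\exp(n\vartheta x^TWx/2-n\vartheta^2/4)$. Let $x'$ be an independent copy of $x$. The even moments of $\sqrt n\,x^Tx'$ are at most those of $N(0,1)$, so
\[
\E L(W)^2=\E\exp\left(n\vartheta^2(x^Tx')^2/2\right)\le(1-\vartheta^2)^{-1/2}.
\]
The difference to be bounded is $\E[L(W)(V_\varphi(W+M)-v_\varphi(M))]$. By \eqref{eq:lip} and the Gaussian Poincar\'e inequality, $V_\varphi(W+M)$ has variance at most $2/n$. Apply Cauchy--Schwarz.
\end{proof}

\begin{lem}\label{lem:transfer}
Let $\psi$ be a Lipschitz function of the mean of a profile of order at most $k$, and let $\psi^*(X)$ be its maximum over partitions. Let $a\in\R$ and $\zeta\in(0,1)$. For all small $\varepsilon$ and large $n$:
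\begin{enumerate}
\item if $\psi^*(W)\le a+o_P(1)$, then $\psi^*\le a+\zeta$ on $\N_n(k,\varepsilon)$;
\item if $\psi^*(W+M_0)\ge a-o_P(1)$, then $\psi^*\ge a-\zeta$ on $\Y_n(k,\varepsilon)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Lambda\ge3$ exceed the Lipschitz constant of $\psi$. Then $\varphi=\min\{(\psi-a+1)_+/\Lambda,1\}$ is a score. By \eqref{eq:ref}, we have $\E V_\varphi(X^{\rm ER})\le1/\Lambda+o(1)$ in the first case and $\E V_\varphi(X^{\rm SBM})\ge1/\Lambda-o(1)$ in the second. Take $\varepsilon\le\zeta/(2\Lambda)$.
\end{proof}

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

Abbe, E., Fan, J., Wang, K., Zhong, Y., 2020. Entrywise eigenvector analysis of random matrices with low expected rank. Ann. Statist. 48.

Abbe, E., Sandon, C., 2018. Proof of the achievability conjectures for the general stochastic block model. Comm. Pure Appl. Math. 71.

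Backhausz, \'A., Szegedy, B., 2022. Action convergence of operators and graphs. Canad. J. Math. 74.

Bafna, M., Hsieh, J.-T., Kothari, P., 2025. Rounding large independent sets on expanders. STOC.

Banks, J., Mohanty, S., Raghavendra, P., 2021. Local statistics, semidefinite programming, and community detection. SODA.

Banks, J., Moore, C., Neeman, J., Netrapalli, P., 2016. Information-theoretic thresholds for community detection in sparse networks. COLT.

Barak, B., Brand\~ao, F., Harrow, A., Kelner, J., Steurer, D., Zhou, Y., 2012. Hypercontractivity, sum-of-squares proofs, and their applications. STOC.

Bogdanov, A., Trevisan, L., 2006. On worst-case to average-case reductions for NP problems. SIAM J. Comput. 36.

Bordenave, C., Lelarge, M., Massouli\'e, L., 2018. Nonbacktracking spectrum of random graphs: community detection and nonregular Ramanujan graphs. Ann. Probab. 46.

Brailovskaya, T., van Handel, R., 2024. Universality and sharp matrix concentration inequalities. Geom. Funct. Anal. 34.

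Brennan, M., Bresler, G., 2020. Reducibility and statistical-computational gaps from secret leakage. COLT.

Buhai, R.-D., Hua, Y., Steurer, D., V\'ari-Kakas, A., 2025. Finding colorings in one-sided expanders. arXiv:2508.02825.

David, R., Feige, U., 2016. On the effect of randomness on planted 3-coloring models. STOC.

Decelle, A., Krzakala, F., Moore, C., Zdeborov\'a, L., 2011. Asymptotic analysis of the stochastic block model for modular networks and its algorithmic applications. Phys. Rev. E 84.

Dembo, A., Montanari, A., Sen, S., 2017. Extremal cuts of sparse random graphs. Ann. Probab. 45.

Deng, S., Ling, S., Strohmer, T., 2021. Strong consistency, graph Laplacians, and the stochastic block model. J. Mach. Learn. Res. 22.

Dong, D., McKenzie, T., 2026. Bethe Hessian recovery through the Kesten--Stigum regime. arXiv:2610.41802.

Gu\'edon, O., Vershynin, R., 2016. Community detection in sparse networks via Grothendieck's inequality. Probab. Theory Related Fields 165.

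Harrow, A., Montanaro, A., 2013. Testing product states, quantum Merlin-Arthur games and tensor optimization. J. ACM 60.

Hopkins, S., Steurer, D., 2017. Efficient Bayesian estimation from few samples: community detection and related problems. FOCS.

Impagliazzo, R., Paturi, R., Zane, F., 2001. Which problems have strongly exponential complexity? J. Comput. System Sci. 63.

Khot, S., Kindler, G., Mossel, E., O'Donnell, R., 2007. Optimal inapproximability results for MAX-CUT and other 2-variable CSPs? SIAM J. Comput. 37.

Montanari, A., Reichman, D., Zeitouni, O., 2015. On the limitation of spectral methods: from the Gaussian hidden clique problem to rank-one perturbations of Gaussian tensors. NeurIPS.

Montanari, A., Sen, S., 2016. Semidefinite programs on sparse random graphs and their application to community detection. STOC.

Nourdin, I., Peccati, G., 2012. Normal Approximations with Malliavin Calculus. Cambridge University Press.

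Sohn, Y., Wein, A., 2025. Sharp phase transitions in estimation with low-degree polynomials. STOC.

Su, L., Wang, W., Zhang, Y., 2020. Strong consistency of spectral clustering for stochastic block models. IEEE Trans. Inform. Theory 66. arXiv:1710.06191.

}
\end{document}
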